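\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\title{Tightness of effective resistances driven by a log-correlated Gaussian field in every dimension and at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the electric network on a fine lattice in $\mathbb R^d$ whose edge resistances are $e^{\gamma\phi}$, where $\phi$ is a regularized log-correlated Gaussian field. For every $d\ge2$ and every $\gamma>0$ we prove that the logarithm of the resistance across a cube, suitably centered, has exponential tails uniformly in the regularization and the mesh. Earlier tightness results required $\gamma$ to be small. For $d\geq3$ the proof reveals the field from the finest scale to the coarsest, and uses a Poincar\'e inequality obtained from two-dimensional slices.
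\end{abstract}

\section{Introduction}

Fix $d\ge2$ and $\gamma>0$. For an integer $n\geq1$, let $\phi_n$ be the smooth centered Gaussian field on $\mathbb R^d$ with
\begin{equation}\label{phi}
\EE[\phi_n(x)\phi_n(y)]=\int_{4^{-n}}^1e^{-|x-y|^2/2t}\,\frac{dt}{2t}.
\end{equation}
This is a log-correlated field cut off at scale $2^{-n}$. For $d=2$ it is the white noise approximation of the Gaussian free field.

Let $\zeta$ be a positive integer and put $N=2^n\zeta$. An edge $e$ of $N^{-1}\mathbb Z^d$ with midpoint $m_e$ receives the resistance $e^{\gamma\phi_n(m_e)}$. Restrict this network to the box
\[
D(a,q)=[-a,a]\times[-qa,qa]^{d-1},
\]
and let $R^n_{a,qa,\zeta}$ be the effective resistance between its two extreme layers of vertices in the first coordinate direction. We always assume $Na\min(1,q)\ge1$.

Ding and Wang \cite[Theorem 1.1]{DW} proved that these resistances are tight when $d=2$, $\gamma$ is small and $\zeta\ge\sqrt n$. Our main result needs none of these three assumptions.

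\begin{thm}\label{main}
Let $\gamma>0$.
\begin{enumerate}
\item[(i)] Let $d\ge3$. There are $q_0<1$ and positive numbers $\lambda_n$, depending only on $d$ and $\gamma$, with the following property. For $a>0$ and $q>q_0$ there are $C,c>0$ such that
\[
\PP\big(|\log(\lambda_nN^{d-2}R^n_{a,qa,\zeta})|>x\big)\le Ce^{-cx}\qquad\text{for all }n,\zeta\ge1,\ x>0.
\]
\item[(ii)] Let $d=2$. For $q>0$ there are $C,c>0$ such that
\[
\PP\big(|\log R^n_{a,qa,\zeta}|>x\big)\le Ce^{-cx}\qquad\text{for all }n,\zeta,a\ge1,\ x>0.
\]
\end{enumerate}
\end{thm}

In particular, the logarithm of the resistance across a cube has bounded variance for all $d$ and $\gamma$. This includes $\gamma\ge\sqrt{2d}$, where the multiplicative chaos degenerates. Part (i) is the main point of the paper. Part (ii) takes a short additional argument.

The normalization $\lambda_n$ also serves for other shapes, which are easiest to describe in the continuum. A \emph{weight} is a Borel function that is locally bounded away from $0$ and $\infty$. The conductance, or weighted modulus, of a family $\Gamma$ of curves for a weight $w$ is
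\[
\cC_w(\Gamma)=\inf\Big\{\int w\rho^2\,dx:\ \rho\ge0\text{ Borel},\ \int_\eta\rho\,ds\ge1\text{ for all rectifiable }\eta\in\Gamma\Big\}.
\]
Such a $\rho$ is called \emph{admissible}. For a field $f$ we write $\cC(\Gamma,f)=\cC_{e^{\gamma f}}(\Gamma)$. We call $\Gamma$ \emph{proper} if its curves lie in a bounded set, their diameters are bounded away from zero, and $\cC_1(\Gamma)>0$. We call $\Gamma$ \emph{wide} if for every non-constant curve $\eta$ there is a similarity $S$ such that every curve close enough to $\eta$ has a subcurve in $S\Gamma$. Closeness always refers to the uniform distance modulo parameterization.

\begin{thm}\label{cont}
Let $d\ge3$ and $\gamma>0$. For every proper wide family $\Gamma$ there are $C,c>0$ such that
\[
\PP\big(|\log(\cC(\Gamma,\phi_n)/\lambda_n)|>x\big)\le Ce^{-cx}\qquad\text{for all }n\ge1,\ x>0.
\]
\end{thm}

The crossings of a spherical shell with arbitrary radii form a wide family. So do the curves that join two disjoint closed balls centered at $x$ and $y$, however small, inside a bounded neighborhood of $\overline B(x,|x-y|)$; see Lemma \ref{geom}.

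Theorem \ref{main} also identifies the time scale on which the random walk crosses a cube. Merge each of the two extreme layers of the network on $D(1,1)$ into one vertex. Let $T_{n,\zeta}$ be the expected commute time between these two vertices, given the field.

\begin{cor}\label{commute}
For $0<\gamma<\sqrt{2d}$, the variables $\log\big(\lambda_n2^{-\gamma^2n/2}N^{-2}T_{n,\zeta}\big)$, $n,\zeta\geq1$, form a tight family. For $d=2$, $\lambda_n$ is to be replaced by $1$.
\end{cor}

\begin{rmk}
A complete analogue of (ii) in dimension $d\ge3$ would allow every $q>0$ and would be uniform in $a\geq 1$ after scaling by $a^{d-2}$. We have not proved this. For $q\le q_0$ we obtain only one of the two bounds: the resistance is not much smaller than $N^{2-d}/\lambda_n$. The other bound seems to require a way of joining two flows, which we lack outside the plane. We also make no claim about convergence, or about tightness of the paths of the walk at large $\gamma$.
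\end{rmk}

\subsection{Background and related work}

Biskup, Ding and Goswami \cite{BDG} studied the network built from the planar discrete free field. For every $\gamma$ they showed that resistances are subpolynomial in the size of the box. Ding and Wang \cite{DW} obtained estimates up to constants for small $\gamma$ and deduced tightness of the walk. They identified the main difficulty, which is to show that a small box carries little of the electric energy. They resolved it by an induction that uses both planarity and the smallness of $\gamma$.

In higher dimensions the closest work is that of Armstrong, Bou-Rabee and Kuusi \cite{ABK}. For every $d\ge2$ they construct the scaling limit of the diffusion in a log-correlated potential, and they control the coarse-grained conductivity of a cube uniformly in the cutoff. Their conclusions are much stronger than tightness, but they assume weak disorder. High-contrast homogenization \cite{AK,AKL} has no smallness assumption, but it describes boxes much larger than the correlation length, whereas here the two are comparable.

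For distances in place of resistances, tightness was developed in \cite{DD,DF,DDDF} in the plane and by Ding, Gwynne and Zhuang \cite{DGZ} in all dimensions. We take three devices from \cite{DF,DDDF,DW}: a percolation argument for tails after the coarse scales are removed, the fact that an independent field of bounded variance has a bounded effect, and the use of symmetries of the field to compare shapes. Lemma \ref{planarcrude} is the duality and concentration argument of \cite{BDG}. The compactness criterion for curves comes from Aizenman and Burchard \cite{AB}. For $d=2$ we combine the energy decay across annuli from \cite{DW} with the method of Talagrand \cite{T} and Benjamini, Kalai and Schramm \cite{BKS}, which Benjamini and Rossignol \cite{BR} applied to i.i.d.\ resistances.

\subsection{Outline}

The derivative of the log-conductance with respect to the field is $\gamma\mu$, where $\mu$ is the normalized energy measure. For $d\ge3$ and large $\gamma$ we do not know that $\mu(Q)$ is small for all small cubes $Q$ at once, since a cube on which the coarse field is high may have a large capacity. We avoid this question by revealing the fine scales first. The variance contributed by scale $2^{-t}$ is then controlled by
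\[
\max_Q\ \EE\big[\mu(Q)\,\big|\,\text{scales finer than }2^{-t}\big],
\]
where $Q$ ranges over cubes of side $2^{-t}$. The coarse field is averaged \emph{before} the maximum is taken, so its exceptional points play no role. It is therefore enough to show that, in the fine field alone, all these cubes have small capacity.

\textbf{Section \ref{s2}} collects deterministic facts, and \textbf{Section \ref{s3}} reduces the problem to a continuum field with finite range of dependence. \textbf{Section \ref{s4}} defines $\lambda_n$, proves a superexponential upper tail for conductances, and shows that wide families reach the order $\lambda_n$ with positive probability. \textbf{Section \ref{s5}} shows that $\lambda_{n-t}\le C2^{t/2}\lambda_n$, a loss smaller than the gain $2^{-(d-2)t}$ from scaling. \textbf{Section \ref{s6}} completes the proofs.

\subsection*{Convention on constants}
Positive constants $C,c$ may vary between occurrences. They may depend on $d$, $\gamma$ and the fixed shapes under discussion, but never on $n$, $\zeta$ or the scale indices. Cubes are closed, $rQ$ is the cube concentric with $Q$ and $r$ times as large, and $\cQ_m$ is the set of dyadic cubes of side $2^{-m}$.

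\section{Preliminaries on conductances}\label{s2}

\subsection{Curve families}

The conductance is countably subadditive in $\Gamma$. If every curve of $\Gamma$ has a subcurve in $\Gamma'$, then $\cC_w(\Gamma)\le\cC_w(\Gamma')$.

A box $D$ also stands for the family of curves in $D$ joining its left and right faces. For a cube $Q$, let $\Gamma_Q$ be the family of curves in the shell $3Q\setminus\operatorname{int}Q$ that join its two boundaries. In both cases $\cC_w$ equals the infimum of $\int w|\nabla u|^2$ over Lipschitz functions with the values $0$ and $1$ on the two terminal sets \cite[Proposition 2.17]{HK}. For a planar rectangle $D$ and a smooth $w$, passing to the conjugate potential gives the classical duality
\begin{equation}\label{dual}
\cC_w(D)\,\cC_{1/w}(\text{top--bottom crossings of }D)=1.
\end{equation}

Suppose that each curve of $\Gamma$ has $M$ non-overlapping subcurves of diameter greater than $3\sqrt d\,2^{-m}$. Each such subcurve contains a member of $\Gamma_Q$, where $Q\in\cQ_m$ contains its starting point. Taking the maximum of admissible functions for these families and dividing by $M$, we get
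\begin{equation}\label{many}
\cC_w(\Gamma)\le M^{-2}\sum_{Q\in\cQ_m:\ Q\text{ meets a curve of }\Gamma}\cC_w(\Gamma_Q).
\end{equation}

\subsection{The energy measure}

Let $\Gamma$ be proper. The admissible functions in $L^2(w\,dx)$ form a convex set. Let $\rho$ be the element of least norm in its closure. The \emph{energy measure} is the probability measure $\mu=w\rho^2dx/\cC_w(\Gamma)$. It is supported on the closure of the union of the curves.

\begin{lem}\label{energy}
For every weight $w'$,
\begin{equation}\label{twosided}
\Big(\int\frac w{w'}\,d\mu\Big)^{-1}\le\frac{\cC_{w'}(\Gamma)}{\cC_w(\Gamma)}\le\int\frac{w'}w\,d\mu .
\end{equation}
If $Q$ is a cube and all curves of $\Gamma$ have diameter greater than $\diam(3Q)$, then
\begin{equation}\label{local}
\mu(Q)\le\cC_w(\Gamma_Q)/\cC_w(\Gamma).
\end{equation}
\end{lem}

\begin{proof}
Testing $\cC_{w'}$ with approximations of $\rho$ gives the upper bound in \eqref{twosided}. If $\rho'$ is admissible, the minimality of $\rho$ gives $\cC_w(\Gamma)\le\int w\rho\rho'$. By Cauchy--Schwarz,
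\[
\cC_w(\Gamma)^2\le\Big(\int w'\rho'^2\Big)\,\cC_w(\Gamma)\int\frac w{w'}\,d\mu,
\]
which is the lower bound.

If $\sigma$ is admissible for $\Gamma_Q$, then $\max(\rho'\mathbf 1_{Q^c},\sigma)$ is admissible for $\Gamma$, because a curve meeting $Q$ must leave $3Q$. Letting $\rho'\to\rho$ gives $\cC_w(\Gamma)\le(1-\mu(Q))\cC_w(\Gamma)+\cC_w(\Gamma_Q)$.
\end{proof}

We use \eqref{twosided} in two ways. First, $f\mapsto\log\cC(\Gamma,f)$ is $\gamma$-Lipschitz and differentiable in the uniform norm, with derivative $\gamma\mu$. Second, for random weights and a constant $M$,
\begin{equation}\label{perturb}
\EE\big[(w'(x)/w(x))^{\pm1}\mid w\big]\le M\ \text{ for all }x
\quad\Longrightarrow\quad
\EE\big[(\cC_{w'}(\Gamma)/\cC_w(\Gamma))^{\pm1}\big]\le M,
\end{equation}
where both signs are meant on each side. When an independent centered Gaussian field of variance at most $v$ is added to $f$, this applies with $M=e^{\gamma^2v/2}$.

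\subsection{Gaussian inequalities}

We recall three standard facts; see \cite{Bo,Ch}. Let $f$ be a continuous centered Gaussian field on a compact set, with covariance $K$ and variance at most $v$. Let $F(f)$ have derivative $\gamma\nu$, where $\nu=\nu(f)$ is a positive measure of mass at most one. A superscript $\tau$ means evaluation at $e^{-\tau}f+\sqrt{1-e^{-2\tau}}f'$, with $f'$ an independent copy of $f$. Then
\begin{gather}
\PP(|F-\EE F|\geq x)\le2e^{-x^2/(2\gamma^2v)},\label{conc}\\
\Var F=\gamma^2\int_0^\infty e^{-\tau}\,\EE\iint K\,d\nu\,d\nu^\tau\,d\tau\le\gamma^2\,\EE\iint K\,d\nu\,d\nu.\label{poinc}
\end{gather}
Finally, Nelson's hypercontractive inequality gives, for $Z=Z(f)\in[0,1]$,
\begin{equation}\label{nelson}
\EE[ZZ^\tau]\le\|Z\|_{1+e^{-\tau}}^2\le(\EE Z)^{1+\tanh(\tau/2)}.
\end{equation}

\section{Approximations of the field and of the network}\label{s3}

For positive random variables, $X\approx Y$ means that they can be coupled so that $\PP(|\log(X/Y)|>x)\le Ce^{-cx}$ for all $x>0$. This relation is transitive, up to a change of constants.

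\subsection{A field with finite range of dependence}

A \emph{seed} is a radial, positive definite Schwartz function $\kappa$ with $\kappa(0)=1$. Its field at level $n$ is the centered Gaussian field with covariance $\int_0^{n\log2}\kappa(e^u(x-y))\,du$. Thus $\phi_n$ has seed $e^{-|x|^2/2}$.

Fix a seed supported in the unit ball, for instance a normalized self-convolution of a radial bump function. Let $g_0,g_1,\dots$ be independent centered Gaussian fields, the covariance of $g_j$ being the above integral over $[j\log2,(j+1)\log2]$. Put
\[
h_{m,n}=\sum_{m\le j<n}g_j,\qquad h_n=h_{0,n},
\]
with empty sums equal to zero. The covariance of $h_{m,n}$ vanishes at distances at least $2^{-m}$. For $m\le n$, the field $h_{m,n}(2^{-m}\cdot)$ has the law of $h_{n-m}$.

By scaling, $2^{-j}\sup_Q|\nabla g_j|$ has a uniform Gaussian tail when $Q$ has side at most $9\cdot2^{-j}$. Combining this with the tail of the field at one point, we get, for cubes $Q$ of side at most $3\cdot2^{-m}$,
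\begin{equation}\label{sup}
\PP\big(\sup_Q|h_{l,m}|>x\big)\le Ce^{-cx^2/(m+1)}.
\end{equation}

\begin{lem}\label{seed}
For proper $\Gamma$ we have $\cC(\Gamma,\phi_n)\approx\cC(\Gamma,h_n)$. For a fixed similarity $S$ we have $\cC(S\Gamma,h_n)\approx\cC(\Gamma,h_n)$. The constants do not depend on $\Gamma$.
\end{lem}

\begin{proof}
Write a seed as $\kappa(x)=\EE e^{i\xi\cdot x}$ and let $V=\log|\xi|$. Since $\xi$ has a Schwartz density, $\EE|V|<\infty$. The spectral measure of the field at level $n$ is rotation invariant. In the logarithmic radial variable $v$ it has density $\PP(V\le v)-\PP(V\le v-n\log2)$. For two seeds, the total variation of the difference of the spectral measures is therefore at most
\[
2\int|\PP(V\le v)-\PP(V'\le v)|\,dv\le2\EE|V|+2\EE|V'|.
\]
Take a field whose spectral measure is the minimum of the two. Each of the two fields is obtained from it by adding an independent field of bounded variance, so \eqref{perturb} shows that the two conductances are related by $\approx$.

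This proves the first claim. If $S$ has ratio $s$, then $\cC(S\Gamma,h_n)=s^{d-2}\cC(\Gamma,h_n\circ S)$, and $h_n\circ S$ has seed $\kappa(s\,\cdot)$. This proves the second.
\end{proof}

\subsection{Comparison with the lattice}

Let $f$ be $\phi_n$ or $h_n$, and let $N\ge2^n$. As $f$ and $-f$ have the same law, we may give the edges of $N^{-1}\mathbb Z^d$ the \emph{conductances} $c_e=e^{\gamma f(m_e)}$. For $x$ in the lattice cell $v+[0,1/N)^d$, let $x_1,\dots,x_J$ be the edge midpoints within $\ell^\infty$-distance $3/N$ of $v$. The number $J$ depends only on $d$. Define the weights
\[
w^\pm(x)=\Big(\frac1J\sum_{j=1}^Je^{\pm\gamma f(x_j)}\Big)^{\pm1}.
\]
Let $Q_v$ be the cube of side $1/N$ centered at a vertex $v$, and $Q_e$ the cube of side $2/N$ centered at $m_e$. If $e=\{v,v'\}$, then $Q_v\cup Q_{v'}\subset Q_e$, and $w^+\ge c_e/J$ on $Q_e$.

\begin{lem}\label{lattice}
Let $D$ be a non-degenerate box with corners in the lattice, and let $R$ be its left--right lattice resistance. Then
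\begin{equation}\label{sandwich}
c\,\cC_{w^-}(D)\le N^{2-d}/R\le C\,\cC_{w^+}(D).
\end{equation}
Moreover, for every random weight $b$ independent of $f$,
\begin{equation}\label{discretize}
\cC_{bw^\pm}(D)\approx\cC_{be^{\gamma f}}(D).
\end{equation}
The constants do not depend on $D$, $N$ or $b$.
\end{lem}

\begin{proof}
On a cell, $w^-\le Jc_e$ for each of its edges $e$. Multilinear interpolation of the lattice potential thus gives the first inequality in \eqref{sandwich}.

For the second, let $u$ be Lipschitz on $D$ with the values $0$ and $1$ on the two faces. Set $u_v=u(v)$ on these faces, and let $u_v$ be the mean of $u$ on $Q_v\cap D$ elsewhere. The Poincar\'e inequality, with a boundary condition if $e$ touches one of the two faces, gives $(u_v-u_{v'})^2\le CN^{d-2}\int_{Q_e\cap D}|\nabla u|^2$. Multiply by $c_e$ and sum over $e$.

For \eqref{discretize}, consider the fields $\Phi(x,j)=f(x_j)$ and $\Phi'(x,j)=f(x)$. Split $f=\sum_{l<n}f_l$ into independent dyadic layers as above. Put $\epsilon_l=2^{(l-n)/2}$ and
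\[
U^\pm(x,j)=\frac12\sum_{l<n}\Big(\epsilon_l\big(f_l(x_j)+f_l(x)\big)\pm\epsilon_l^{-1}\big(f_l(x_j)-f_l(x)\big)\Big).
\]
Since $\Var(f_l(x_j)-f_l(x))\le C(2^l/N)^2\le C\epsilon_l^4$, both fields $U^\pm$ have bounded variance. Expanding the products shows that
\[
\Cov U^+-\Cov U^-=\Cov\Phi-\Cov\Phi'
\]
as kernels. Hence $\Phi+\tilde U^-$ and $\Phi'+\tilde U^+$ have the same law, where $\tilde U^\pm$ are copies of $U^\pm$ independent of everything else.

Form the weights $w^\pm$ from each of these fields. Adding $\tilde U$ multiplies $w^\pm(x)$ by $(\sum_jp_je^{\pm\gamma\tilde U(x,j)})^{\pm1}$, for a probability vector $(p_j)$ independent of $\tilde U$. By Jensen's inequality, this factor and its inverse have bounded conditional means, so \eqref{perturb} applies. The weights formed from $\Phi'$ both equal $e^{\gamma f}$, and \eqref{discretize} follows.
\end{proof}

\section{Tail and crossing estimates}\label{s4}

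In this section $d\ge2$. Fix $p_0>0$ with $3^d(2p_0)^{5^{-d}}\le1/2$, and define
\[
X_n=\cC(\Gamma_{[0,1]^d},h_n),\qquad\lambda_n=\inf\{x:\PP(X_n>x)\le p_0\}.
\]
Then $\PP(X_n>\lambda_n)\le p_0\le\PP(X_n\ge\lambda_n)$. By scaling,
\begin{equation}\label{scaling}
\cC(\Gamma_Q,h_{m,n})\overset d=2^{-(d-2)m}X_{(n-m)_+}\qquad\text{for }Q\in\cQ_m.
\end{equation}

\subsection{The upper tail}

\begin{prop}\label{upper}
For every proper $\Gamma$ and all $n\geq0$, $x>0$,
\[
\PP\big(\cC(\Gamma,h_n)>e^x\lambda_n\big)\le Ce^{-cx^{3/2}}.
\]
In particular $\EE\,\cC(\Gamma,h_n)\le C\lambda_n$.
\end{prop}

\begin{proof}
We may assume that $x$ is large. Put $m=\lceil\sqrt x\rceil$. Call $Q\in\cQ_m$ \emph{open} if
\[
\cC(\Gamma_Q,h_{m,n})>p_0^{-1}2^{\gamma^2m/2}\lambda_n.
\]
By \eqref{perturb}, $\EE[X_{(n-m)_+}/X_n]\le2^{\gamma^2m/2}$. With \eqref{scaling} and Markov's inequality, this shows that $Q$ is open with probability at most $2p_0$. Cubes whose integer labels are congruent modulo $5$ are open independently.

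Every curve of $\Gamma$ meets all the cubes of some chain of $\ell\ge c2^m$ distinct cubes in which consecutive cubes touch. There are at most $C2^{dm}3^{d\ell}$ such chains. So the probability that one of them is entirely open is at most
\[
C2^{dm}3^{d\ell}(2p_0)^{5^{-d}\ell}\le C2^{dm-\ell}.
\]
Outside this event each curve meets a cube $Q$ that is not open, and leaves $3Q$. Subadditivity then gives $\cC(\Gamma,h_{m,n})\le C2^{dm+\gamma^2m/2}\lambda_n\le e^{x/2}\lambda_n$.

Finally, by \eqref{sup}, $\gamma|h_{m\wedge n}|\le x/2$ on a bounded set containing the curves, except with probability $C2^{dm}e^{-cx^2/m}$.
\end{proof}

\subsection{A Russo--Seymour--Welsh type estimate}

\begin{prop}\label{rsw}
There is $q_0\in(0,1)$ with the following property. If $\Gamma$ is proper and wide, or if $\Gamma=D(a,q)$ with $q\ge q_0$, then for some $\delta>0$,
\begin{equation}\label{positive}
\PP\big(\cC(\Gamma,h_n)\ge\delta\lambda_n\big)\ge\delta\qquad\text{for all }n\geq0.
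\end{equation}
\end{prop}

We first record a geometric fact.

\begin{lem}\label{geom}
Every non-constant curve $\eta$ has a subcurve, with endpoints $x\neq y$, whose diameter is attained only by the pair $\{x,y\}$. In particular this subcurve lies in $\overline B(x,|x-y|)$. Moreover, there are $q<1$ and a similarity $S$ such that all curves close to $\eta$ have a subcurve in the family $SD(1,q)$.
\end{lem}

\begin{proof}
Let $\ell=\diam\eta$, and take a shortest parameter interval whose endpoints are mapped to points at distance $\ell$. This gives the subcurve.

Choose coordinates with $x=0$ and $y=\ell e_1$. The width of the subcurve in a direction $e_j$, $j\ge2$, is less than $\ell$, since a pair realizing the width $\ell$ would be a second diameter. Let $\ell'<\ell$ be the largest of these widths. Any curve at distance less than $\epsilon$ from $\eta$ crosses a fixed box of length $\ell-2\epsilon$ and width $\ell'+2\epsilon$. Take $\epsilon<(\ell-\ell')/4$.
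\end{proof}

\begin{proof}[Proof of Proposition \ref{rsw}]
We first pass to a compact family of curves. By Proposition \ref{upper} there are numbers $A_m$, independent of $n$, such that
\[
\EE\sum_{Q\in\cQ_m:\ Q\cap[-1,2]^d\neq\emptyset}\cC(\Gamma_Q,h_n)\le A_m\lambda_n.
\]
Choose integers $M_m$ with $\sum_mA_mM_m^{-2}\le p_0/4$. Let $\mathcal K$ consist of the curves of $\Gamma_{[0,1]^d}$ which, for every $m$, have fewer than $M_m$ non-overlapping subcurves of diameter greater than $3\sqrt d\,2^{-m}$. By \eqref{many}, the remaining curves have expected conductance at most $p_0\lambda_n/4$. Therefore
\begin{equation}\label{compact}
\PP\big(\cC(\mathcal K,h_n)\ge\lambda_n/2\big)\ge p_0/2.
\end{equation}
For each $\epsilon>0$, the curves of $\mathcal K$ can be cut into a bounded number of pieces of diameter at most $\epsilon$. Polygonal approximation shows that $\mathcal K$ is totally bounded. The space of curves is complete \cite{AB}, so $\overline{\mathcal K}$ is compact. Its members have diameter at least $1$.

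By Lemma \ref{geom} and compactness, there are $q_0<1$ and similarities $S_1,\dots,S_r$ such that each curve of $\mathcal K$ has a subcurve in some $S_iD(1,q_0)$. Thus, for $\Gamma=D(1,q_0)$,
\[
\cC(\mathcal K,h_n)\le\sum_{i\le r}\cC(S_i\Gamma,h_n).
\]
For a wide $\Gamma$ the same inequality holds with other similarities, by compactness and the definition. In either case \eqref{compact} shows that some term is at least $\lambda_n/2r$ with probability at least $p_0/2r$. Lemma \ref{seed} now gives \eqref{positive}. Other values of $a$ and $q\ge q_0$ follow from Lemma \ref{seed} and monotonicity in $q$.
\end{proof}

\section{Comparison of conductances at different scales}\label{s5}

This section is devoted to the following estimate.

\begin{prop}\label{growth}
If $d\ge3$, then $\lambda_{n+t}\ge c\,2^{-t/2}\lambda_n$ for all $n,t\ge0$.
\end{prop}

A direct use of \eqref{perturb} loses the factor $2^{-\gamma^2t/2}$, which is too much when $\gamma$ is large. Instead we let the current pass through the $t$ new layers along two-dimensional slices, where duality makes the loss subexponential.

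\subsection{A Poincar\'e inequality from planar slices}

\begin{lem}\label{planarcrude}
If $d=2$, then $\log\lambda_n\le C\sqrt{n+1}$.
\end{lem}

\begin{proof}
By \eqref{dual}, $\log\cC(D(1,1),h_n)$ has a symmetric law, and hence mean zero. Compare \eqref{conc} with \eqref{positive}.
\end{proof}

The restriction of $h_n$ to a plane in $\mathbb R^d$ is a planar field with a seed supported in the unit disk. So Proposition \ref{upper} and Lemma \ref{planarcrude} apply to it.

\begin{lem}\label{slices}
Let $d\ge3$ and $P=[-1,1]^d$. For a large integer $t$ put $k=\lceil\sqrt t\rceil$ and $b=e^{\gamma h_{k,t}}$. There is a positive variable $Y$, determined by $h_{k,t}$, such that $\EE Y\le2^{t/4}$ and the following holds. If $u$ is Lipschitz on $P$, $\alpha<\alpha'$, and both $\{u\le\alpha\}$ and $\{u\ge\alpha'\}$ have volume at least $1/2$, then
\[
(\alpha'-\alpha)^2\le Y\int_Pb|\nabla u|^2.
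\]
\end{lem}

\begin{proof}
\textbf{Step 1: bad squares in a slice.}
Let $S$ be a slice of $P$ parallel to two coordinate axes, identified with $[-1,1]^2$. In Steps 1 and 2, conductances are computed in the plane of $S$. Call a dyadic square $Q\subset S$ of side $2^{-s}$, $s\ge0$, \emph{bad} if
\[
\cC(\Gamma_Q,-h_{k,t})>2^{s+t/8},
\]
and \emph{good} otherwise. With $s'=s\wedge t$, this conductance is at most
\[
\exp\big(\gamma\sup_{3Q}|h_{s'\wedge k,\,s'\vee k}|\big)\ \cC(\Gamma_Q,-h_{s',t}).
\]
By \eqref{sup}, the supremum exceeds $x$ with probability at most $C4^ke^{-cx^2/t}$. The last factor has the law of the planar variable $X_{t-s'}$, which is controlled by Proposition \ref{upper} and Lemma \ref{planarcrude}. Hence $Q$ is bad with probability at most $Ce^{-c(s+t)}$.

Let $\beta(S)$ be the minimum of $1$ and the sum of the areas of the bad squares of all sizes. Then $\EE\beta(S)\le Ce^{-ct}$.

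For each good $Q$ of side $2^{-s}$, choose $\rho_Q$ admissible for $\Gamma_Q$, supported in $3Q$, with $\int\rho_Q^2/b\le2\cdot2^{s+t/8}$. Put $\rho=\sum_{Q\text{ good}}|Q|\rho_Q$. At level $s$ there are $4^{s+1}$ squares, and their triples have bounded overlap. Thus
\begin{equation}\label{rhonorm}
\Big(\int\rho^2/b\Big)^{1/2}\le C\sum_{s\ge0}\big(4^s\,16^{-s}\,2^{s+t/8}\big)^{1/2}\le C2^{t/16}.
\end{equation}

\textbf{Step 2: an inequality on a slice.}
Let $u:S\to[0,1]$ be smooth. By Sard's theorem, for almost every $v$ the set $\{u=v\}$ is a finite disjoint union of smooth loops and of smooth arcs with endpoints on $\partial S$, and $u-v$ changes sign across each of them. Each such curve $\eta$ cuts $S$ into two parts. One of them, which we call $I(\eta)$, has diameter at most $C\diam\eta$. Two points lying outside all the sets $I(\eta)\cup\eta$ are separated by none of the curves, so $u-v$ has the same sign at both. Therefore
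\[
\min\big(|\{u<v\}|,|\{u>v\}|\big)\le\Big|\bigcup_\eta I(\eta)\Big|.
\]
For each $\eta$ choose a dyadic square $Q\subset S$ that meets $\eta$ and has side in $(\diam\eta/10,\diam\eta/5]$. Then $\eta$ leaves $3Q$, and $I(\eta)\subset CQ$. If $Q$ is good, then $|I(\eta)|\le C|Q|\le C\int_\eta\rho$. The sets $I(\eta)$ with bad $Q$ cover an area of at most $C\beta(S)$. So the minimum above is at most $C\beta(S)+C\int_{\{u=v\}}\rho$.

Now integrate over $v$, and use the coarea formula, Cauchy--Schwarz and \eqref{rhonorm}. This gives
\begin{equation}\label{sliceineq}
\begin{aligned}
\iint_{S\times S}|u(x)-u(y)|\,dx\,dy&=2\int_0^1|\{u<v\}|\,|\{u>v\}|\,dv\\
&\le C\beta(S)+C2^{t/16}\Big(\int_Sb|\nabla u|^2\Big)^{1/2}.
\end{aligned}
\end{equation}

\textbf{Step 3: averaging over slices.}
Let $\bar\beta_i$ be the average of $\beta(S)$ over the slices parallel to $e_i$ and $e_{i+1}$, with indices modulo $d$. Put $\bar\beta=\sum_i\bar\beta_i$.

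Pass from a uniform point of $P$ to an independent one by changing one coordinate at a time. The two points in the $i$th step lie in a common slice parallel to $e_i,e_{i+1}$, and each is uniform in it. Compare both with an independent uniform point of that slice. By \eqref{sliceineq},
\[
\iint_{P\times P}|u(x)-u(y)|\,dx\,dy\le C_1\bar\beta+C_12^{t/16}\Big(\int_Pb|\nabla u|^2\Big)^{1/2}
\]
for smooth $u:P\to[0,1]$, and by approximation for Lipschitz $u:P\to[0,1]$.

After an affine change and truncation, we may assume in the lemma that $\alpha=0$, $\alpha'=1$ and $0\le u\le1$. The left side is then at least $1/2$. On the event $\{C_1\bar\beta\le1/4\}$ we can therefore take $Y=C2^{t/8}$. On its complement, the $L^1$ Poincar\'e inequality and Cauchy--Schwarz allow $Y=C\int_Pb^{-1}$, a variable with second moment at most $e^{Ct}$.

It remains to bound the probability of the complement. Since $d\ge3$, each family of slices has a transversal coordinate. Cutting its range into intervals of length $2^{-k}$ expresses $\bar\beta_i$ as the average of $2^{k+1}$ variables in $[0,1]$, each of mean at most $Ce^{-ct}$. Those with even index are independent, and so are those with odd index. For large $t$, Hoeffding's inequality gives $\PP(C_1\bar\beta>1/4)\le C\exp(-c2^k)$. Hence
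\[
\EE Y\le C2^{t/8}+Ce^{Ct}\exp(-c2^{\sqrt t})\le2^{t/4}.\qedhere
\]
\end{proof}

\subsection{Adding fine layers}

\begin{proof}[Proof of Proposition \ref{growth}]
Let $D=D(1/2,2)$. By Proposition \ref{upper}, it is enough to show that
\begin{equation}\label{goal}
\PP\big(\cC(D,h_{n+t})\ge c2^{-t/2}\lambda_n\big)\ge c.
\end{equation}
For bounded $t$ this follows from \eqref{positive} and \eqref{perturb}. So let $t$ be large, and put $k=\lceil\sqrt t\rceil$ and $b=e^{\gamma h_{n+k,n+t}}$.

Take $N=2^n$ and $f=h_n$ in Lemma \ref{lattice}. Let $R$ be the lattice resistance of $D(1,1)$, with conductances $c_e$. By that lemma and Proposition \ref{rsw},
\begin{equation}\label{start}
\PP(N^{2-d}/R\ge c\lambda_n)\ge c.
\end{equation}

Let $u$ be Lipschitz on $D$ with the values $0$ and $1$ on the two faces. Extend it by these constants to $\mathbb R\times[-2,2]^{d-1}$. For each vertex $v$ of $D(1,1)$, let $u_v$ be a median of $u$ on $Q_v$. Then $u_v$ equals $0$ and $1$ on the two faces of $D(1,1)$. Rescaling Lemma \ref{slices} to $Q_e$ gives variables $Y_e$, determined by $b$, such that $\EE Y_e\le2^{t/4}$ and
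\[
(u_v-u_{v'})^2\le Y_eN^{d-2}\int_{Q_e}b|\nabla u|^2\qquad\text{for }e=\{v,v'\}.
\]
Multiply by $c_e/Y_e$ and sum over $e$. This yields $\cC_{bw^+}(D)\ge cN^{2-d}/R'$, where $R'$ is the resistance of $D(1,1)$ with edge resistances $Y_e/c_e$.

The $Y_e$ are independent of $h_n$. Using the unit current for $R$ as a test flow for $R'$, we get $\EE[R'\mid h_n]\le2^{t/4}R$. By \eqref{start} and Markov's inequality, $\cC_{bw^+}(D)\ge c2^{-t/4}\lambda_n$ with probability at least $c$. By \eqref{discretize}, the same holds for $\cC(D,h_n+h_{n+k,n+t})$, with smaller constants.

Finally, add the missing field $h_{n,n+k}$. By \eqref{perturb}, this costs a factor of at most $C2^{\gamma^2k/2}$, outside an event whose probability is as small as we wish. Since $2^{\gamma^2k/2}\le2^{t/4}$ for large $t$, \eqref{goal} follows.
\end{proof}

\section{Concentration for resistance}\label{s6}

\subsection{Dimensions three and higher}

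\begin{prop}\label{lower}
Let $d\ge3$, and let $\Gamma$ be a proper family satisfying \eqref{positive}. Then
\[
\PP\big(\cC(\Gamma,h_n)\le e^{-L}\lambda_n\big)\le Ce^{-cL}\qquad\text{for all }n\geq0,\ L>0.
\]
\end{prop}

\begin{proof}
We may assume that $L$ is large. Let $\psi$ be smooth, with $0\le\psi'\le1$, equal to $0$ on $(-\infty,-L]$ and to $L/4$ on $[-L/2,\infty)$. Put
\[
G=\log(\cC(\Gamma,h_n)/\lambda_n),\qquad F=\psi(G).
\]
By \eqref{positive}, $\EE F\ge\delta L/4$. We must bound $\PP(F=0)$.

Let $\cF_t=\sigma(g_j:j\ge t)$ and $F_t=\EE[F\mid\cF_t]$. This is a reverse martingale, with $F_t=\EE F$ for $t\ge n$. Let $t<n$. As a function of $g_t$, the variable $F_t$ has derivative $\gamma\mu_t$, where
\[
\mu_t=\EE[\psi'(G)\mu\mid\cF_t]
\]
and $\mu$ is the energy measure. The covariance of $g_t$ is bounded and has range $2^{-t}$, and $\mu_t$ has mass at most one. Applying \eqref{poinc} conditionally on $\cF_{t+1}$, we find
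\begin{equation}\label{increment}
\EE(F_t-F_{t+1})^2\le C\,\EE\max_{Q\in\cQ_t}\mu_t(Q).
\end{equation}
Only $C2^{dt}$ cubes, those meeting a fixed bounded set, are relevant here.

Put $T=\lceil10L\rceil$ and let $T\le t<n$. Let $E_t\in\cF_t$ be the event that every relevant cube satisfies
\[
\cC(\Gamma_Q,h_{t,n})\le2^{t/8}\,2^{-(d-2)t}\lambda_{n-t}.
\]
By \eqref{scaling} and Proposition \ref{upper}, $\PP(E_t^c)\le C2^{dt}e^{-ct^{3/2}}\le Ce^{-t}$. By Proposition \ref{growth} and $d\geq3$, the right side of the last display is at most $C2^{-3t/8}\lambda_n$.

If $\psi'(G)\ne0$, then $\cC(\Gamma,h_n)\ge e^{-L}\lambda_n$. So on $E_t$, inequality \eqref{local} gives
\[
\psi'(G)\mu(Q)\le\min\Big\{1,\ Ce^L\,2^{-3t/8}\exp\big(\gamma\sup_{3Q}h_t\big)\Big\}.
\]
The field $h_t$ is independent of $\cF_t$. For each fixed $Q$, \eqref{sup} shows that the exponential exceeds $2^{t/8}$ with probability at most $Ce^{-ct}$. Taking conditional expectations, we obtain on $E_t$, for all $Q$ simultaneously,
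\[
\mu_t(Q)\le Ce^L2^{-t/4}+Ce^{-ct}.
\]
Sum \eqref{increment} over $T\leq t<n$. Since $e^L2^{-T/4}\le e^{-L/2}$, we conclude that $\Var F_T\le Ce^{-cL}$.

Given $\cF_T$, the variable $F$ is a $\gamma$-Lipschitz function of $h_{T\wedge n}$, whose variance is at most $T$. Hence \eqref{conc} and Chebyshev's inequality give
\[
\PP(F=0)\le\PP(|F-F_T|\ge\delta L/8)+\PP(|F_T-\EE F|\ge\delta L/8)\le Ce^{-cL}.\qedhere
\]
\end{proof}

\subsection{Dimension two}

In the plane, scaling gives no gain. Instead we prove the following bound, and duality does the rest.

\begin{prop}\label{bounded}
If $d=2$, then $\sup_n\lambda_n<\infty$.
\end{prop}

Suppose that $\lambda_n=\max_{m\le n}\lambda_m=e^W$ with $W\ge1$. We must bound $W$ independently of $n$. Choose $a>1$ and $\epsilon>0$ with $a-\epsilon\ge1$ and $aq_0+\epsilon\le1$, and put $D=D(a,q_0)$. Let $\mu$ be the energy measure of $\cC(D,h_n)$. A very weak form of energy decay will suffice.

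\begin{lem}\label{decay}
For $t\le n$ we have $\EE\max_{Q\in\cQ_t}\mu(Q)\le C\exp(-ce^{-2W}t)$.
\end{lem}

\begin{proof}
Let $u$ be the minimizing potential, so that $\mu=e^{\gamma h_n}|\nabla u|^2dx/\cC(D,h_n)$ on $D$. Almost every level set of $u$ consists of arcs from the top to the bottom of $D$. Indeed, any other component would cut off a region on which replacing $u$ by a constant lowers the energy.

Let $Q$ be a small square meeting $D$, and let $\omega$ be the oscillation of $u$ on $D\cap3Q$. Almost every level attained there contains a curve of $\Gamma_{3Q}$. The coarea formula and Cauchy--Schwarz give
\[
\omega^2\le\cC(\Gamma_{3Q},-h_n)\,\cC(D,h_n)\,\mu(9Q\setminus3Q).
\]
Next let $\chi$ equal $1$ on $Q$ and $0$ outside $3Q$. Let $u_0$ be a value of $u$ on $D\cap3Q$, chosen to be the boundary value if $3Q$ meets the left or right side. Testing the equation for $u$ with $\chi^2(u-u_0)$ and optimizing over $\chi$ gives Caccioppoli's inequality
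\[
\cC(D,h_n)\,\mu(Q)\le4\omega^2\,\cC(\Gamma_Q,h_n).
\]
The two inequalities together imply
\begin{equation}\label{hole}
\mu(Q)\le\frac{H}{1+H}\,\mu(9Q),\qquad H=H(Q,h_n):=4\,\cC(\Gamma_Q,h_n)\,\cC(\Gamma_{3Q},-h_n).
\end{equation}

Fix a square of $\cQ_t$ meeting $D$, with $t$ large. For $s\le t$, let $Q_s$ be the concentric square of side $2^{-s}$, and let $O_s$ be the oscillation of $h_s$ on $9Q_s$. Then $H(Q_s,h_n)\le e^{\gamma O_s}H(Q_s,h_{s,n})$.

The variable $H(Q_s,h_{s,n})$ depends only on $h_{s,n}$ in the shell $9Q_s\setminus\operatorname{int}Q_s$. If $s'\ge s+5$, the two shells are at distance greater than $2^{-s'}$. So these variables are independent as $s$ runs over the multiples of $5$. By scaling, Proposition \ref{upper} and $\lambda_{n-s}\le e^W$, the probability that $H(Q_s,h_{s,n})>Me^{2W}$ tends to zero uniformly as $M\to\infty$. Also,
\[
\sum_{s\le t}O_s\le C\sum_{j<t}2^{-j}\sup_{9Q_j}|\nabla g_j|,
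\]
and the terms on the right are i.i.d.\ with Gaussian tails.

By Chernoff's bound there is therefore a constant $M'$ with the following property. With probability at least $1-C8^{-t}$, at least $t/10$ multiples $s\le t$ of $5$ are large enough for \eqref{hole} to apply and satisfy $H(Q_s,h_n)\le M'e^{2W}$. Since $9Q_{s+5}\subset Q_s$, iterating \eqref{hole} then gives $\mu(Q_t)\le\exp(-ce^{-2W}t)$. A union bound over the $C4^t$ squares finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Let $\psi$ be smooth, with $0\le\psi'\le1$, $\psi=0$ on $(-\infty,0]$ and $\psi(x)\ge x-1$. Put
\[
F=\frac1{4\epsilon^2}\int_{[-\epsilon,\epsilon]^2}\psi\big(\log\cC(D+z,h_n)\big)\,dz.
\]
By \eqref{positive}, $\EE F\ge cW-C$. Every crossing of $D+z$ contains a crossing of $D(1,1)$. So $F=0$ whenever $\cC(D(1,1),h_n)\le1$, which by \eqref{dual} has probability at least $1/2$. Hence $\Var F\ge cW^2$ if $W$ is large.

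The derivative of $F$ is $\gamma\nu$, where $\nu$ is at most the average of the energy measures of the boxes $D+z$. By stationarity and Lemma \ref{decay}, for $t\le n$,
\[
\max_{Q\in\cQ_t}\EE\,\nu(3Q)\le C4^{-t},\qquad\EE\max_{Q\in\cQ_t}\nu(3Q)\le C\exp(-ce^{-2W}t).
\]
Splitting the covariance of $h_n$ into layers in \eqref{poinc} gives
\[
\Var F\le C\sum_{t<n}\int_0^\infty e^{-\tau}\sum_{Q\in\cQ_t}\EE[\nu(3Q)\nu^\tau(3Q)]\,d\tau.
\]
Note that $\sum_Q\nu(3Q)\le9$. By the first bound above and \eqref{nelson}, the sum over $Q$ is at most $C4^{-t\tanh(\tau/2)}$. By the second bound, it is at most $C\exp(-ce^{-2W}t)$. Therefore
\[
\Var F\le C\sum_{t\ge0}\min\Big\{\frac1{1+t},\ \exp(-ce^{-2W}t)\Big\}\le CW.
\]
Comparing the two estimates for the variance shows that $W\le C$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{cont}]
Propositions \ref{upper}, \ref{rsw} and \ref{lower} give the bound for $h_n$. Lemma \ref{seed} transfers it to $\phi_n$.
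\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D_N$ be the convex hull of the lattice points in $D(a,q)$. Its sides are at least half as long as those of $D(a,q)$. By Lemmas \ref{seed} and \ref{lattice}, it suffices to prove exponential tails for $\log(\cC(D_N,h_n)/\lambda_n)$ when $d\ge3$, and for $\log\cC(D_N,h_n)$ when $d=2$.

(i) The crossings of $D_N$ belong to the fixed family of curves in $D(a,q)$ of diameter at least $a$. So Proposition \ref{upper} gives the upper tail. For large $N$, every crossing of $D(a,q_0)$ contains a crossing of $D_N$. So Propositions \ref{rsw} and \ref{lower} give the lower tail. The finitely many remaining pairs $(n,\zeta)$ are covered by \eqref{conc}.

(ii) Apply \eqref{many} with a fixed large $m=m(q)$ and with $M\ge ca$. The sum has at most $Ca^2$ terms. By Propositions \ref{upper} and \ref{bounded} and stationarity, each term has bounded mean. Thus $\EE\,\cC(D_N,h_n)\le C$. The same argument applies to the top--bottom crossings and the field $-h_n$, so \eqref{dual} gives $\EE[\cC(D_N,h_n)^{-1}]\le C$. Markov's inequality completes the proof.
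\end{proof}

\begin{proof}[Proof of Corollary \ref{commute}]
The commute time identity \cite{LP} gives $T_{n,\zeta}=2R^n_{1,1,\zeta}\sum_ec_e$. Here the sum is over the edges in $D=D(1,1)$, and edges within a merged layer are kept as loops. We have
\[
c\int_Dw^-\le N^{-d}\sum_ec_e\le C\int_Dw^+.
\]
The functional $w\mapsto\int_Dw$ satisfies \eqref{twosided}, with $\mu$ proportional to $w\,dx$ on $D$. So the proof of \eqref{discretize} gives $\int_Dw^\pm\approx\int_De^{\gamma\phi_n}$. For $\gamma<\sqrt{2d}$, Kahane's theorem \cite{K} states that the martingale $2^{-\gamma^2n/2}\int_De^{\gamma\phi_n}$ converges almost surely to a finite positive limit. The claim now follows from Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and A. Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).
\bibitem{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi. Anomalous scaling limit of a Brownian particle in a log-correlated potential. arXiv:2610.12335.
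\bibitem{AK} S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. \emph{Invent. Math.} 242 (2025).
\bibitem{AKL} S. Armstrong, T. Kuusi and A. Loher. Homogenization at a polynomial scale in high contrast. arXiv:2609.27647.
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31 (2003).
\bibitem{BR} I. Benjamini and R. Rossignol. Submean variance bound for effective resistance of random electric networks. \emph{Comm. Math. Phys.} 280 (2008).
\bibitem{BDG} M. Biskup, J. Ding and S. Goswami. Return probability and recurrence for the random walk driven by two-dimensional Gaussian free field. \emph{Comm. Math. Phys.} 373 (2020).
\bibitem{Bo} V. I. Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.
\bibitem{Ch} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.
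\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132 (2020).
\bibitem{DD} J. Ding and A. Dunlap. Liouville first-passage percolation: subsequential scaling limits at high temperature. \emph{Ann. Probab.} 47 (2019).
\bibitem{DGZ} J. Ding, E. Gwynne and Z. Zhuang. Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension. arXiv:2310.03996.
\bibitem{DW} J. Ding and J. Wang. Tightness for random walks driven by the two-dimensional Gaussian free field at high temperature. arXiv:2409.18492.
\bibitem{DF} J. Dub\'edat and H. Falconet. Liouville metric of star-scale invariant fields: tails and Weyl scaling. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{HK} J. Heinonen and P. Koskela. Quasiconformal maps in metric spaces with controlled geometry. \emph{Acta Math.} 181 (1998).
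\bibitem{K} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem{LP} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.
\bibitem{T} M. Talagrand. On Russo's approximate zero-one law. \emph{Ann. Probab.} 22 (1994).
\end{thebibliography}

\end{document}
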